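# Linear Matroid Parity is in Quasi-NC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derandomize the Isolation Lemma for linear matroid parity, using weights of $O(\log^2 m)$ bits that depend only on the number $m$ of lines. This places linear matroid parity in quasi-NC². It also gives a quasi-polynomial hitting set for symbolic matrices with rank-two skew-symmetric coefficients. For matching in general graphs, it improves the circuit size $n^{O(\log^2 n)}$ of Svensson and Tarnawski to $n^{O(\log n)}$. A variant of the argument shows that testing whether a general graph has a unique perfect matching is in NC², answering a question of Lovász.

## 1. Introduction

Let $A$ be a $2r\times 2m$ matrix over a field $\mathbb F$. Its column set $V$ is partitioned into pairs $\ell_i=\{a_i,b_i\}$, called *lines*. For $S\subseteq[m]$, put $V(S)=\bigcup_{i\in S}\ell_i$. A *parity base* is a set $B\subseteq[m]$ such that $V(B)$ is a basis of $\mathbb F^{2r}$. We assume $1\le r\le m$ and $m\ge2$.

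The *linear matroid parity* problem asks for a parity base. It contains both general graph matching and linear matroid intersection. Lovász showed that it is in P [Lov80] and that its decision version is in randomized NC [Lov79].

### Previous results

- Isolating weights of $O(\log^2 n)$ bits are known for bipartite matching, by Fenner, Gurjar and Thierauf [FGT], and for matroid intersection, by Gurjar and Thierauf [GT].
- For general graph matching, Svensson and Tarnawski [ST] obtained weights of $O(\log^3 n)$ bits. Their algorithm takes time $O(\log^3 n)$ on $n^{O(\log^2 n)}$ processors.
- Gurjar, Oki and Raj [GOR] placed the *fractional* relaxation of linear matroid parity in quasi-NC. They state the integral problem as open.
- In 2026, Chatterjee, Ghosh, Gurjar, Raj and Thierauf [CGGRT] placed bipartite matching, noncommutative rank and the decision version of linear matroid intersection in NC. For parity instances, noncommutative rank computes only the fractional relaxation [OS].

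To my knowledge, no quasi-NC algorithm for linear matroid parity was known, and the bounds of [ST] were the best for general graphs.

### New results

**Theorem 1.** For every $m$ there is an explicit list $\mathcal W_m$ of $m^{O(\log m)}$ vectors in $\mathbb Z_{\ge0}^m$, with entries at most $m^{O(\log m)}$, that has the following property. Take any field, any instance with $m$ lines that has a parity base, and any costs $c\in\mathbb Z^m$. For at least $3/4$ of the $w\in\mathcal W_m$, exactly one of the minimum-cost parity bases has minimum $w$-weight among them.

Quasi-NC² means uniform circuits of quasi-polynomial size and depth $O(\log^2 n)$, where $n$ is the input length. Skew-symmetric matrices always have zero diagonal.

**Corollary 2.**

1. Over $\mathbb Q$ or a fixed finite field, deciding whether a parity base exists, and finding one of minimum cost for polynomially bounded integer costs, are in quasi-NC² with size $n^{O(\log n)}$. In particular this holds for perfect matching in general graphs.
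2. Over these fields, the decision problem is in randomized NC² with $O(\log^2 n)$ random bits.
3. Over any field with at least $m^{C\log m}$ elements, for an absolute constant $C$, there is an explicit hitting set of size $m^{O(\log m)}$ for the polynomials $\det(\sum_{i=1}^m x_iA_i)$ with each $A_i$ skew-symmetric of rank at most two.

**Theorem 3.** The following problems are in NC² for general graphs.

1. Given a perfect matching $M$ and integer weights written in binary, find another perfect matching of weight at most that of $M$, or report that none exists.
2. Decide whether a graph has exactly one perfect matching.

Part 2 was known for bipartite graphs [KVV]. The general case is a question of Lovász from the 1980s; see [Ngu].

### The idea

Gupta, Sharma and Tewari [GST] isolate a perfect matching in bipartite graphs of logarithmic genus. They sort solutions by an additive *signature* that takes polynomially many values, and show that at most one candidate survives in each class. They then separate the survivors by the hashing of Fredman, Komlós and Szemerédi [FKS]. Their signature is a homology class, so their count depends on the genus.

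Our argument resembles this scheme, with a signature that needs no surface: the weight itself. Linear algebra shows that all small modifications of an instance together have only polynomially many optimal weights (Section 2). The main work is to decompose the difference of two optimal bases recursively, using only optima of such modifications (Section 4). We can then hash for $O(\log m)$ rounds (Section 3).

The use of successive rounds comes from [FGT]. The dimension count is in the spirit of basis isolation [AGKS]. Laminar dual solutions were used for isolation in [ST]. The one deep result we use is the optimality certificate of Iwata and Kobayashi [IK], stated as Theorem 7.

## 2. Signatures and pieces

A *bordering* of $A$ is a matrix $\hat A$ obtained by appending at most two rows and at most two columns, with arbitrary entries in $\mathbb F$.

For $S\subseteq[m]$, take the submatrix of $\hat A$ consisting of all rows, the columns $V(S)$, and the appended columns. Let $f_{\hat A}(S)$ be its determinant, or $0$ if it is not square. Call $S$ a *solution* of $\hat A$ if $f_{\hat A}(S)\neq0$.

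Let $\omega:[m]\to\mathbb Z^d$ be a weight function. We extend it additively to sets and compare its values lexicographically. A set $S$ is **$\omega$-extremal** if it is a minimum-weight solution of some bordering. Its *signature* is $\omega(S)$.

**Lemma 4.** For every $\omega$, the $\omega$-extremal sets have at most $N:=9(8m+5)^4$ distinct signatures.

*Proof.* Fix the numbers of appended rows and columns; there are nine choices. There are at most $8m+4$ appended entries, and each term of a determinant uses at most four of them. Hence
$$f_{\hat A}=\sum_\mu \mu(\hat A)\,g_\mu ,$$
where $\mu$ ranges over the monomials of degree at most four in the appended entries. The functions $g_\mu:2^{[m]}\to\mathbb F$ do not depend on those entries. So all the functions $f_{\hat A}$ lie in one vector space of dimension at most $N$.

Borderings with pairwise different optimal weights have linearly independent functions. Indeed, in a nontrivial linear combination, choose the participating bordering with the smallest optimal weight and evaluate at one of its optimal solutions. Every other term vanishes there. ∎

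A *hierarchy* on a nonempty finite set $Z$ is a rooted tree whose leaves are the elements of $Z$ and whose internal nodes each have two children. We identify each node with the set of leaves below it. A *piece* is a nonempty set $S\setminus S'$, where $S$ is a node and $S'$ is empty or a descendant of $S$. The next lemma is standard tree balancing.

**Lemma 5.** Every piece $P$ with $|P|\ge2$ is a disjoint union of at most four pieces, each of size at most $2|P|/3$.

*Proof.* Suppose first that $P$ is a node. Descend through larger children to the first node $S''$ of size at most $2|P|/3$. Its size exceeds $|P|/3$, so $S''$ and $P\setminus S''$ suffice.

Otherwise let $P=S\setminus S'$, and let $S=S_0\supset\dots\supset S_k=S'$ be the path in the tree. Take the last $i$ with $|S_i\setminus S'|>|P|/2$. Then
$$P=(S\setminus S_i)\sqcup(S_i\setminus S_{i+1})\sqcup(S_{i+1}\setminus S').$$
The first and third sets have size at most $|P|/2$. The middle set is a node, which we split by the first case unless it is a singleton. Discard any empty sets. ∎

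For a fixed parity base $B$, write $\delta_S=\mathbf 1_{B\triangle S}-\mathbf 1_B$. This vector lies in $\{0,\pm1\}^m$, has support $S$, and is additive over disjoint unions.

**Theorem 6 (structure).** Suppose $A$ has at least two parity bases of minimum $\omega$-weight. Then there are two such bases $B\ne B'$ and a hierarchy on $B\triangle B'$ with the following property. For every node $S$, there are $\omega$-extremal sets $E,E'$ with $\delta_S=\mathbf 1_E-\mathbf 1_{E'}$.

We first deduce Theorem 1 from this statement.

## 3. Proof of Theorem 1

Let $\rho=\lceil\log_{3/2}m\rceil$, and let $L$ be the least power of two that is at least $12m\rho N^{32}$. Choose $p_1,\dots,p_\rho$ independently and uniformly from the first $L$ primes. These primes are polynomially bounded in $m$. Put
$$h_j(i)=3^i\bmod p_j,\qquad \omega_j=(c,h_1,\dots,h_j).$$

Define
$$\mathcal D_j=\{\mathbf 1_{E_1}-\mathbf 1_{E_2}-\mathbf 1_{E_3}+\mathbf 1_{E_4}: E_1,\dots,E_4\text{ are }\omega_j\text{-extremal}\}.$$
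An $\omega_{j+1}$-extremal set is also $\omega_j$-extremal, so $\mathcal D_{j+1}\subseteq\mathcal D_j$. By Lemma 4, the map $v\mapsto h_j\cdot v$ takes at most $N^4$ values on $\mathcal D_j$.

For the analysis only, define sets of *candidates* $\mathcal C_j$ and *survivors* $\mathcal K_j$:

- $\mathcal K_0$ consists of $0$, the unit vectors and their negatives.
- $\mathcal C_j$ consists of the vectors in $\{0,\pm1\}^m$ that are sums of four members of $\mathcal K_{j-1}$, with repetition allowed.
- $\mathcal K_j=\mathcal C_j\cap\mathcal D_j$.

All these sets contain $0$. Note that $\mathcal C_j$ does not depend on $p_j,\dots,p_\rho$. Say that round $j$ *succeeds* if $v\mapsto h_j\cdot v$ is injective on $\mathcal C_j$.

**All rounds succeed with probability at least $3/4$.** If round $j$ succeeds, each of the at most $N^4$ values has at most one survivor, so $|\mathcal K_j|\le N^4$. Also $|\mathcal K_0|\le N^4$.

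Fix primes for which all rounds before $j$ succeed. Then $|\mathcal C_j|\le N^{16}$. For distinct $u,v\in\mathcal C_j$, the integer $\sum_i(u_i-v_i)3^i$ is nonzero, by uniqueness of balanced ternary expansions. Its absolute value is below $3^{m+1}$, so it has at most $3m$ prime divisors. If $h_j\cdot u=h_j\cdot v$, then $p_j$ is one of them. Thus round $j$ fails with probability at most $3mN^{32}/L\le1/(4\rho)$.

**If all rounds succeed, the $\omega_\rho$-minimum parity base is unique.** Suppose not, and apply Theorem 6 to $\omega_\rho$. Every piece $P=S\setminus S'$ satisfies
$$\delta_P=\delta_S-\delta_{S'}\in\mathcal D_\rho\subseteq\mathcal D_j\qquad\text{for all }j\le\rho.$$

We claim that $\delta_P\in\mathcal K_j$ whenever $|P|\le(3/2)^j$. This is clear for $j=0$. For $j\ge1$, the piece $P$ is a disjoint union of at most four pieces of size at most $(3/2)^{j-1}$, either by Lemma 5 or because it is a singleton. By induction $\delta_P\in\mathcal C_j$, and so $\delta_P\in\mathcal K_j$.

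In particular, both $0$ and $\mathbf 1_{B'}-\mathbf 1_B$ belong to $\mathcal C_\rho$. But $h_\rho(B)=h_\rho(B')$, which contradicts the success of round $\rho$.

Finally, let $\Delta$ be $m$ times the $L$-th prime. The scalar weight $w=\sum_j\Delta^{\rho-j}h_j$ orders subsets exactly as $(h_1,\dots,h_\rho)$ does. Let $\mathcal W_m$ list these weights for all $L^\rho$ choices of primes. ∎

## 4. Proof of the structure theorem

Replace $\omega$ by a scalar weight $c\in\mathbb Z^m$ that orders all subsets of $[m]$ in the same way. This changes neither the optimal bases nor the extremal sets.

For a skew-symmetric matrix $Q$, call an index set $Y$ *feasible* if the principal submatrix $Q[Y]$ is nonsingular. The empty set is feasible. We use three standard facts.

- We have $\det Q[Y]=(\operatorname{Pf}Q[Y])^2$. The Pfaffian is a signed sum over the perfect matchings on $Y$ in the support graph of $Q$. In particular, feasible sets have even size.
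- If $|U|$ is odd and $Q[U]$ has a one-dimensional kernel, that kernel is spanned by $(\pm\operatorname{Pf}Q[U-u])_{u\in U}$.
- *Exchange* [Bou]: if $F,F'$ are feasible and $e\in F\triangle F'$, then $F\triangle\{e,e'\}$ is feasible for some $e'\in F\triangle F'$ with $e'\ne e$.

### 4.1 The dual certificate

A family is *laminar* if any two members are nested or disjoint. A pair *crosses* a set if exactly one of its elements lies in the set.

**Theorem 7 (Iwata–Kobayashi [IK]).** Suppose $A$ has a parity base. For any weights $c$ there exist:

- a parity base $B$;
- a finite set $V^*=V\sqcup T$ and a set $B^*\subseteq V^*$ with $B^*\cap V=V(B)$;
- a matrix $A^*=(I\mid C^*)$ over $\mathbb F$, with rows indexed by $B^*$, columns indexed by $V^*$, and the identity in the columns $B^*$;
- a laminar family $\Lambda$ of subsets of $V^*$, called *blossoms*;
- functions $y:V^*\to\mathbb R$ and $q:\Lambda\to\mathbb R_{>0}$.

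They satisfy the following conditions.

**(I1)** For each blossom $H$, the set $H\cap V$ is a union of lines, and $|H\cap T|$ is odd.

**(I2)** With column blocks $V$, $T\setminus B^*$, $T\cap B^*$, the matrix $A^*$ is row-equivalent to a matrix
$$\begin{pmatrix}A&0&*\\ *&I&*\end{pmatrix}.$$

**(I3)** $y(\ell_i)=-c_i$ for $i\in B$, and $y(\ell_i)=c_i$ for $i\notin B$.

**(I4)** If $C^*_{uv}\ne0$, then $y(u)+y(v)\ge q_{uv}$, where $q_{uv}$ is the sum of $q(H)$ over the blossoms crossed by $\{u,v\}$.

**(I5)** $y(T)=\sum_{H\in\Lambda}q(H)$.

*Correspondence with [IK].* These are the data held by their algorithm when it terminates; see Sections 3–5 and 11 of the arXiv version. Our $y$ equals their potential $p$ outside $B^*$ and $-p$ on $B^*$. At termination every blossom is normal, and $T$ consists of one tip and one bud per blossom. A blossom meets $T$ in its own tip and in the tips and buds of its proper sub-blossoms, which gives the parity in (I1).

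Conditions (I2), (I3) and (I4) are their (BT1), (DF1) and (DF2). Condition (I5) is the sum of their equations (DF3), which apply to every tip–bud pair by (BT2). We omit blossoms with $q=0$ from $\Lambda$ and leave $T$ unchanged.

Define a skew-symmetric matrix on $V^*$ by
$$Q=\begin{pmatrix}0&C^*\\-(C^*)^{\mathsf T}&0\end{pmatrix},$$
and let $\Gamma$ be its support graph. A set $Y$ is feasible for $Q$ exactly when $B^*\triangle Y$ is a column basis of $A^*$.

Define the *slack* of $Y$ by
$$\sigma(Y)=y(Y)-\sum_{H\in\Lambda:\ |H\cap Y|\text{ odd}}q(H).$$
If $M$ is a perfect matching of $\Gamma[Y]$ in which $m_H$ edges cross $H$, then
$$\sigma(Y)=\sum_{uv\in M}\big(y(u)+y(v)-q_{uv}\big)+\sum_{H\in\Lambda}2\lfloor m_H/2\rfloor\,q(H).\tag{1}$$
Every term is nonnegative, so $\sigma(Y)\ge0$ whenever $\Gamma[Y]$ has a perfect matching. If $\sigma(Y)=0$, every such matching crosses each blossom at most once. Call $Y$ *tight* if it is feasible and $\sigma(Y)=0$.

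For $S\subseteq[m]$, put $Y_S=T\cup V(S)$. This set meets every blossom in an odd number of elements. By (I3) and (I5),
$$\sigma(Y_S)=c(B\triangle S)-c(B).\tag{2}$$

**Lemma 8.** Let $X\subseteq V^*$ with $|X|\le2$.

(a) There is a bordering $A_X$ whose solutions are exactly the sets $B\triangle S$ for which $X\subseteq Y_S$ and $Y_S\setminus X$ is feasible. Moreover, $A_\emptyset=A$.

(b) If $X\subseteq Y_S$ and $Y_S\setminus X$ is tight, then $B\triangle S$ is extremal.

*Proof.* (a) Start from the matrix in (I2), whose lower rows are indexed by $T\setminus B^*$. Perform these steps in order.

1. Delete the lower rows not indexed by elements of $X$.
2. Delete all columns in $T$ except those in $X\cap B^*$.
3. For each $x\in X\cap V(B)$, append a copy of column $x$.
4. For each $x\in X\cap(V\setminus V(B))$, append a row whose only nonzero entry is a $1$ in column $x$.

Each element of $X$ contributes one row or one column beyond $A$, so the result $A_X$ is a bordering.

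Suppose $X\not\subseteq Y_S$. Then some $x\in X\cap V$ lies on a line outside $S$. The submatrix selected by $B\triangle S$ has two equal columns if $x\in V(B)$, and a zero row otherwise. So $B\triangle S$ is not a solution.

Suppose $X\subseteq Y_S$. Then
$$B^*\triangle(Y_S\setminus X)=\big(V(B\triangle S)\cup(T\setminus B^*)\big)\triangle X.$$
Select these columns in the matrix of (I2) and expand along the selected unit columns of $T\setminus B^*$. In $A_X$, take the submatrix selected by $B\triangle S$ and expand along the rows from step 4. The two resulting matrices agree up to the order of columns. This proves (a).

(b) For sets $S$ with $X\subseteq Y_S$, the parity of $|H\cap(Y_S\setminus X)|$ does not depend on $S$. Hence $\sigma(Y_S\setminus X)$ equals $c(B\triangle S)$ plus a constant independent of $S$. By (1), this slack is nonnegative for every solution of $A_X$. A solution with slack zero therefore has minimum weight. ∎

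By Lemma 8(a) with $X=\emptyset$, together with (1) and (2), the base $B$ is optimal. Let $B'$ be another optimal base, and put
$$Z=B\triangle B',\qquad Y^0=Y_\emptyset,\qquad Y^1=Y_Z.$$
Both $Y^0$ and $Y^1$ are tight. In particular $|T|$ is even, so $V^*$ is not a blossom.

### 4.2 Two lemmas on skew-symmetric matrices

**Lemma 9 (sweeping).** Let $F_0,F_1$ be feasible for a skew-symmetric matrix, and let $F_0\triangle F_1$ be partitioned into pairs. The pairs can be ordered as $\pi_1,\dots,\pi_s$, with any prescribed pair last, so that every set
$$G_i=F_0\triangle(\pi_1\cup\dots\cup\pi_i),\qquad 0\le i\le s,$$
contains a feasible set that omits at most two of its elements.

*Proof.* By swapping $F_0$ and $F_1$ and reversing the order, it suffices to put the prescribed pair first. The case $i=0$ is trivial.

Repeated exchange towards $F_1$ lists $F_0\triangle F_1$ as $e_1,\dots,e_{2s}$, with $F_0\triangle\{e_1,\dots,e_t\}$ feasible for each even $t$. We may choose the odd-numbered elements freely. Take $e_1$ in the prescribed pair. Take $e_{2k+1}$ to be the mate of $e_{2k}$ if that mate is unused, and any unused element otherwise.

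Call a pair *split* when exactly one of its elements has been used. By induction, one pair is split after each odd step, and zero or two pairs are split after each even step.

Order the pairs by first use, and let $e_t$ be the first element used from $\pi_i$.

- If $t$ is even, the feasible set at time $t$ differs from $G_i$ in two elements.
- If $t$ is odd, no pair is split at time $t-1$, and the feasible set at that time differs from $G_i$ exactly in $\pi_i$.

So there is a feasible $F$ with $|F\triangle G_i|\le2$. While $F$ has an element outside $G_i$, remove it together with a second element, by exchange towards $\emptyset$. This keeps $F$ feasible and does not increase $|F\triangle G_i|$. ∎

**Lemma 10 (contraction).** Let $Y\subseteq V^*$ be partitioned into blocks. Suppose that:

- each even block is feasible;
- for each odd block $U$, the kernel of $Q[U]$ is spanned by one nonzero vector $\kappa_U$, which we extend by zeros;
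- every perfect matching of $\Gamma[Y]$ has at most one edge leaving each block.

Then $Y$ is feasible if and only if the matrix $K=(\kappa_U^{\mathsf T}Q\kappa_{U'})$, indexed by the odd blocks, is nonsingular.

*Proof.* Write $Q[Y]=D+E$, where $D$ is the block-diagonal part, and let $d$ be the number of odd blocks. By parity, every perfect matching has exactly $d/2$ edges between blocks. So for an indeterminate $\varepsilon$,
$$\det(D+\varepsilon E)=\varepsilon^d\det Q[Y].$$
Choose a basis of $\mathbb F^Y$ that ends with the vectors $\kappa_U$, which span $\ker D$. In this basis the bilinear form $D+\varepsilon E$ has matrix
$$\begin{pmatrix}D_1+\varepsilon E_{11}&\varepsilon E_{12}\\ \varepsilon E_{21}&\varepsilon K\end{pmatrix},$$
with $D_1$ nonsingular. The coefficient of $\varepsilon^d$ in its determinant is $\det D_1\det K$. Hence $\det Q[Y]$ equals $\det K$ times a nonzero scalar. ∎

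### 4.3 Sweeping through one blossom

For $H\in\Lambda\cup\{V^*\}$, let $Z_H=\{i\in Z:\ell_i\subseteq H\}$. The *children* of $H$ are the maximal blossoms properly contained in $H$. The set $Z_H$ is the disjoint union of its *groups*: the sets $Z_J$ for children $J$, which may be empty, and a singleton for each remaining element of $Z_H$.

**Lemma 11.** The groups of $Z_H$ can be ordered so that $B\triangle S$ is extremal whenever $S$ is the union of an initial segment.

*Proof.* We contract the children of $H$ and the outside of $H$, apply Lemma 9, and lift the result back.

*Step 1: parts.* Partition $V^*$ into *parts*. The *compound* parts are the children of $H$ and, if $H\ne V^*$, the *outside* part $V^*\setminus H$. Each remaining element of $H$ forms a *simple* part.

Each part is a blossom, the complement of a blossom, or a singleton. So (1) gives:

> $(\ast)$ If $\sigma(Y)=0$, every perfect matching of $\Gamma[Y]$ has at most one edge leaving each part.

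In the definition of $\sigma$, replace every blossom that contains $H$, including $H$ itself, by its complement. Call the resulting function $\tilde\sigma$. It agrees with $\sigma$ on sets of even size. Each set in its definition lies within a single part, so
$$\tilde\sigma(Y)=\sum_{\text{parts }J}\tilde\sigma(Y\cap J).\tag{3}$$

*Step 2: states.* Define an index set $\Omega$, with a set $U_\alpha$ for each $\alpha\in\Omega$.

- A compound part $J$ contributes two distinct indices $(J,0)$ and $(J,1)$, with $U_{(J,a)}=J\cap Y^a$.
- A simple part $\{v\}\subseteq Y^1$ contributes one index $v$, with $U_v=\{v\}$.

Every $U_\alpha$ has odd size, by (I1) and because $|Y^0|$ and $|Y^1|$ are even. For $a\in\{0,1\}$, let $F_a$ consist of the indices $(J,a)$ and the simple indices in $Y^a$. The sets $U_\alpha$ with $\alpha\in F_a$ partition $Y^a$.

We claim that each $U_\alpha$ has an element $v_\alpha$ such that $U_\alpha-v_\alpha$ is tight. Choose $a$ with $\alpha\in F_a$. By $(\ast)$, every perfect matching of $\Gamma[Y^a]$ has exactly one edge $vv'$ leaving $U_\alpha$. Grouping the terms of the Pfaffian by this edge gives
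$$0\ne\operatorname{Pf}Q[Y^a]=\sum_{v\in U_\alpha,\ v'\in Y^a\setminus U_\alpha}\pm\operatorname{Pf}Q[U_\alpha-v]\;Q_{vv'}\;\operatorname{Pf}Q[(Y^a\setminus U_\alpha)-v'].$$
Take $v_\alpha=v$ from a nonzero term. Then $U_\alpha-v_\alpha$ is feasible, and it has a perfect matching that extends to one of $\Gamma[Y^a]$. All terms of (1) vanish for the larger matching, and therefore also for the smaller one. This proves the claim.

In particular, $Q[U_\alpha]$ has a one-dimensional kernel. Let $\kappa_\alpha$ span it.

*Step 3: the contracted matrix.* Put $s(\alpha)=\tilde\sigma(U_\alpha)$. Define $K_{\alpha\beta}=\kappa_\alpha^{\mathsf T}Q\kappa_\beta$ if $\alpha,\beta$ come from different parts, and $K_{\alpha\beta}=0$ otherwise. This matrix is skew-symmetric.

If $K_{\alpha\beta}\ne0$, there is an edge $uv$ of $\Gamma$ with $\kappa_\alpha(u)\ne0$ and $\kappa_\beta(v)\ne0$. Then $U_\alpha-u$ and $U_\beta-v$ are feasible, so $\Gamma[U_\alpha\cup U_\beta]$ has a perfect matching. By (1) and (3), $s(\alpha)+s(\beta)\ge0$.

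Obtain $\hat K$ from $K$ by setting to zero all entries with $s(\alpha)+s(\beta)>0$. The Pfaffian expansion gives two facts.

- Every $\hat K$-feasible set $F$ has $s(F)=0$.
- If $s(F)=0$, then $\operatorname{Pf}\hat K[F]=\operatorname{Pf}K[F]$.

By (3), $s(F_a)=\sigma(Y^a)=0$. By $(\ast)$ and Lemma 10, $K[F_a]$ is nonsingular. So $F_0$ and $F_1$ are both $\hat K$-feasible.

*Step 4: sweeping and lifting.* The set $F_0\triangle F_1$ splits into pairs. There is one pair $\{(J,0),(J,1)\}$ for each compound part. There is also one pair $\ell_i$ for each $i\in Z_H$ whose line lies in no child. Apart from the outside pair, these correspond to the groups of $Z_H$. Order the pairs by Lemma 9 applied to $\hat K$, with the outside pair last if it exists.

Take an initial segment that excludes the outside pair. Let $S$ be the union of its groups, and let $G$ be obtained from $F_0$ by flipping its pairs. The sets $U_\alpha$ with $\alpha\in G$ partition $Y_S$ and lie in different parts.

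By Lemma 9, there is a $\hat K$-feasible $F\subseteq G$ with $|G\setminus F|\le2$. Put
$$X=\{v_\alpha:\alpha\in G\setminus F\},\qquad Y=Y_S\setminus X.$$
The set $Y$ consists of the odd blocks $U_\alpha$ for $\alpha\in F$ and the tight blocks $U_\alpha-v_\alpha$ for $\alpha\in G\setminus F$. Since $|F|$ is even, so is $|Y|$. Equation (3) then gives $\sigma(Y)=s(F)=0$.

Also, $K[F]$ is nonsingular by Step 3. By $(\ast)$ and Lemma 10, $Y$ is feasible and hence tight. Lemma 8(b) shows that $B\triangle S$ is extremal. ∎

### 4.4 Building the hierarchy

We construct a hierarchy on each nonempty $Z_H$, from smaller sets $H$ to larger ones. Each nonempty group of $Z_H$ is a singleton or already has a hierarchy. Join these one at a time, in the order given by Lemma 11. For $H=V^*$, this produces a hierarchy on $Z$.

Every internal node $S$ is the union of an initial segment for some $H$. So $\delta_S=\mathbf 1_{B\triangle S}-\mathbf 1_B$ has the required form.

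Every leaf $\{i\}$ is a group of the smallest $H$ that contains $\ell_i$. Thus $\{i\}=S\setminus S'$ for the unions $S'\subset S$ of two consecutive initial segments. Then $\delta_{\{i\}}=\mathbf 1_{B\triangle S}-\mathbf 1_{B\triangle S'}$ also has the required form. This proves Theorem 6. ∎

## 5. Proof of Corollary 2

We use the method of Mulmuley, Vazirani and Vazirani [MVV]. Lovász's matrix $\Phi(x)=\sum_i x_i(a_ib_i^{\mathsf T}-b_ia_i^{\mathsf T})$ satisfies [Lov79]
$$\operatorname{Pf}\Phi(x)=\sum_{\text{parity bases }B}\pm\det A[V(B)]\prod_{i\in B}x_i ,$$
where $A[V(B)]$ is the submatrix with columns $V(B)$.

**Part 1.** All parity bases have $r$ lines, so we may assume $c\ge0$. For each choice of primes in parallel, substitute
$$x_i=t_0^{c_i}t_1^{h_1(i)}\cdots t_\rho^{h_\rho(i)}.$$
The determinant now has $O(\log n)$ variables and polynomial degree in each. Evaluate it on a grid of size $n^{O(\log n)}$. Over a finite field, work in an extension of polynomial size. Each evaluation is in NC² [Ber].

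Interpolate one variable at a time. Each of these $O(\log n)$ stages multiplies by a precomputed inverse Vandermonde matrix of polynomial size, and has depth $O(\log n)$. All numbers have polynomially many bits. We thus obtain all coefficients in depth $O(\log^2 n)$.

Suppose the chosen primes isolate $B$. Then the lexicographically least monomial of the determinant has exponent vector $2\omega_\rho(B)$. Setting $x_i=0$ removes this monomial exactly when $i\in B$. Running these tests in parallel recovers $B$.

For every choice of primes, check whether the recovered set is a parity base, and output a cheapest one that passes. By Theorem 1, an optimal base is found whenever a parity base exists. For graph matching, represent each edge by the unit vectors of its two ends.

**Part 2.** Take $c=0$ and choose the primes at random. If a parity base exists, the substituted determinant is nonzero with probability at least $3/4$. Evaluate it at random values of $t_1,\dots,t_\rho$ from a large enough set of polynomial size, and apply the Schwartz–Zippel lemma. Both choices use $O(\log^2n)$ random bits.

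**Part 3.** Every skew-symmetric matrix of rank at most two has the form $ab^{\mathsf T}-ba^{\mathsf T}$. If $\det\Phi\not\equiv0$, Theorem 1 gives a $w\in\mathcal W_m$ for which $\det\Phi(t^{w_1},\dots,t^{w_m})$ is nonzero. Its degree is at most $2m\max_iw_i$. For each $w$, take the points $(t^{w_1},\dots,t^{w_m})$ for more than that many values of $t$. ∎

## 6. Unique perfect matchings: proof of Theorem 3

In Section 3, the survivors existed only in the analysis. For graphs, once an optimal matching is known, we can compute one survivor per signature. Here the signature of a matching is the set of vertices it misses.

Call edge weights *generic* if distinct edge sets have distinct weights. Write $\operatorname{opt}(X)$ for the minimum-weight perfect matching of $G-X$, when one exists.

**Lemma 12.** Given a graph $G$ with generic weights $w$ and the matching $M=\operatorname{opt}(\emptyset)$, one can compute all existing matchings $\operatorname{opt}(\{u,v\})$ in NC².

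*Proof.* Keep a table indexed by the vertex sets $X$ with $|X|\le10$. Each entry is undefined or is a perfect matching of $G-X$. Initially the only entry is $M$.

In each round, form every symmetric difference of at most five table entries and at most 36 single edges. For each $X$, keep the lightest resulting perfect matching of $G-X$. The old entries are among these candidates. A round has polynomial size and logarithmic depth. Run $\lceil\log_{3/2}|V(G)|\rceil+1$ rounds.

To prove correctness, fix $u,v$ for which $\operatorname{opt}(\{u,v\})$ exists. Add a new edge $e=uv$, possibly parallel to an old one. Choose its weight so that $M'=\operatorname{opt}(\{u,v\})+e$ has the same weight as $M$. Both matchings are optimal in $G+e$. An alternating cycle of $M\triangle M'$ that avoids $e$ would contradict genericity, so $M\triangle M'$ is a single cycle $C$.

We use Edmonds' matching polytope theorem with a laminar optimal dual solution [Edm; Sch, Chapters 25–26]. It gives numbers $y_a$, a laminar family of odd vertex sets $H$, and numbers $z_H>0$, such that every edge $ab$ satisfies
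$$w(ab)\ge y_a+y_b+\sum_{H\text{ crossed by }ab}z_H .$$
Equality holds on $M\cup M'$, and each of $M,M'$ crosses every $H$ exactly once. As in (1), it follows that:

> $(\dagger)$ A matching contained in $M\cup M'$ that crosses each $H$ at most once has minimum weight among the matchings covering the same vertices.

Replace each $H$ containing $u$ by its complement; the family remains laminar. The cycle $C$ crosses each $H$ at most twice. So the nonempty sets $H\cap V(C)$ form a laminar family of intervals of the path $C-e$. Extend this family to a hierarchy on $V(C)$ whose nodes are all intervals.

For each piece, fix a representation $P=S\setminus S'$ and put
$$M_P=\big(M[S']\cup M'[P]\cup M[V(G)\setminus S]\big)\setminus\{e\},$$
where $M[U]$ denotes the edges of $M$ with both ends in $U$. At most four edges of $C-e$ join different sets among $S'$, $P$ and $V(C)\setminus S$. Only their ends and the ends of $e$ can be uncovered, so $M_P$ misses at most ten vertices.

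We check that $M_P$ crosses each $H$ at most once. If $C$ does not cross $H$, then $M$ and $M'$ cross it in the same edge. Otherwise both crossing edges lie on $C$. By laminarity, $H$ splits at most one of $S'$, $P$ and $V(C)\setminus S$. So all edges of $M_P$ crossing $H$ come from just one of $M$ and $M'$.

By $(\dagger)$, $M_P=\operatorname{opt}(X)$ for its set $X$ of missed vertices. Once generated, it therefore stays in the table.

Let $E[P]$ be the set of edges of $C-e$ with both ends in $P$. The set $M_P\triangle M$ differs from $E[P]$ in at most four edges. So the first round generates $M_P$ for all singleton pieces.

Now split a larger piece $P$ into $P_1,\dots,P_k$, with $k\le4$, by Lemma 5. Each $P_i$ is a union of at most two intervals, so at most 16 path edges join different $P_i$. Hence $M_P$ differs from
$$M\triangle(M_{P_1}\triangle M)\triangle\cdots\triangle(M_{P_k}\triangle M)$$
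in at most $4+16+16=36$ edges. After cancelling copies of $M$, this expression uses at most five table entries.

By induction, after round $j+1$ the table contains $M_P$ for all pieces with $|P|\le(3/2)^j$. For $P=V(C)$, this matching is $\operatorname{opt}(\{u,v\})$. ∎

**Proof of Theorem 3(1).** Number the edges $e_1,\dots,e_m$. Replace $w(e_i)$ by $2^{m+1}w(e_i)+2^i$ if $e_i\in M$, and by $2^{m+1}w(e_i)-2^i$ otherwise. The new weights are generic. Another perfect matching is now strictly lighter than $M$ exactly when it was originally no heavier.

Let $G_k$ consist of $M$ and the first $k$ other edges. For every $k\ge1$ in parallel, run the algorithm of Lemma 12 on $G_{k-1}$, starting from $M$. Add the $k$-th edge $uv$ outside $M$ to the table entry for $\{u,v\}$, if that entry is defined. Output any resulting perfect matching that is lighter than $M$.

Every output is valid. If a lighter matching exists, consider the least $k$ for which $G_k$ contains one. That matching uses the $k$-th edge, and $M$ is optimal in $G_{k-1}$. By Lemma 12, this run finds a lighter matching. ∎

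**Proof of Theorem 3(2).** Form the skew-symmetric adjacency matrix with entries $0,\pm1$. If $G$ has a unique perfect matching, an edge belongs to it exactly when deleting that edge makes the determinant zero; compare [RV]. Compute the set $M$ of edges that pass this test, and reject unless it is a perfect matching. Then apply part 1 with zero weights, and accept exactly when no other perfect matching is found. ∎

The results above do not place general matching or linear matroid parity in NC. The hitting set also does not cover matrices with an additional constant term $A_0$.

## References

- [AGKS] M. Agrawal, R. Gurjar, A. Korwar, N. Saxena. Hitting-sets for ROABP and sum of set-multilinear circuits. *SIAM J. Comput.*, 2015.
- [Ber] S. Berkowitz. On computing the determinant in small parallel time using a small number of processors. *Inform. Process. Lett.*, 1984.
- [Bou] A. Bouchet. Representability of Δ-matroids. *Colloq. Math. Soc. János Bolyai* 52, 1988.
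- [CGGRT] A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj, T. Thierauf. Bipartite matching is in NC. ECCC TR26-100, 2026.
- [Edm] J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. *J. Res. Nat. Bur. Standards B*, 1965.
- [FGT] S. Fenner, R. Gurjar, T. Thierauf. Bipartite perfect matching is in quasi-NC. STOC 2016.
- [FKS] M. Fredman, J. Komlós, E. Szemerédi. Storing a sparse table with O(1) worst case access time. *J. ACM*, 1984.
- [GOR] R. Gurjar, T. Oki, R. Raj. Fractional linear matroid matching is in quasi-NC. arXiv:2402.18276.
- [GST] C. Gupta, V. R. Sharma, R. Tewari. Efficient isolation of perfect matching in O(log n) genus bipartite graphs. arXiv:2511.21217.
- [GT] R. Gurjar, T. Thierauf. Linear matroid intersection is in quasi-NC. STOC 2017.
- [IK] S. Iwata, Y. Kobayashi. A weighted linear matroid parity algorithm. *SIAM J. Comput.*, 2022. arXiv:1905.13371.
- [KVV] D. Kozen, U. Vazirani, V. Vazirani. NC algorithms for comparability graphs, interval graphs, and testing for unique perfect matching. FSTTCS 1985.
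- [Lov79] L. Lovász. On determinants, matchings, and random algorithms. FCT 1979.
- [Lov80] L. Lovász. Matroid matching and some applications. *J. Combin. Theory B*, 1980.
- [MVV] K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. *Combinatorica*, 1987.
- [Ngu] L. T. D. Nguyễn. Unique perfect matchings, forbidden transitions and proof nets for linear logic with Mix. arXiv:1901.10247.
- [OS] T. Oki, T. Soma. Algebraic algorithms for fractional linear matroid parity via non-commutative rank. SODA 2023.
- [RV] M. Rabin, V. Vazirani. Maximum matchings in general graphs through randomization. *J. Algorithms*, 1989.
- [Sch] A. Schrijver. *Combinatorial Optimization*. Springer, 2003.
- [ST] O. Svensson, J. Tarnawski. The matching problem in general graphs is in quasi-NC. FOCS 2017. arXiv:1704.01929.
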